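\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}

\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\La}{\mathbb{L}}
\newcommand{\rmax}{\operatorname{r_{max}}}
\newcommand{\rgen}{\operatorname{r_{gen}}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\tA}{\mathsf{A}}
\newcommand{\tB}{\mathsf{B}}
\newcommand{\tC}{\mathsf{C}}
\newcommand{\hs}{\tilde h}

\begin{document}

\title[Maximum rank up to a bounded error]{The maximum rank of forms in many indeterminates, up to an error independent of the degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Write $\rmax(n,d)$ and $\rgen(n,d)$ for the maximum and the generic Waring rank of forms of degree $d$ in $n$ indeterminates over an algebraically closed field of characteristic zero. We prove that, for every sufficiently large fixed $n$, the difference $\rmax(n,d)-\rgen(n,d)$ is bounded as $d$ varies. Thus $\rmax(n,d)=\frac1n\binom{n+d-1}{d}+O(1)$. To our knowledge, the best previous upper bounds in this range were asymptotic to $2\rgen(n,d)$.
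\end{abstract}

\maketitle

\textbf{Keywords:} Waring problem, maximum rank, generic rank, tropical degeneration.

\medskip
\textbf{MSC2020:} 14N07, 15A69, 14T90.

\section{Introduction}

How many $d$th powers of linear forms are needed to write an arbitrary form of degree $d$ in $n$ indeterminates? Call the answer $\rmax(n,d)$, and put $N=\binom{n+d-1}{d}$. A count of parameters gives $\rmax(n,d)\ge N/n$. For a general form this count is correct: by the theorem of Alexander and Hirschowitz \cite{AH}, the generic rank $\rgen(n,d)$ equals $\lceil N/n\rceil$ when $d\ge5$. Special forms may need more summands. For binary forms the maximum is $d$, about twice the generic rank. For ternary forms, De Paris \cite{D} proved that $\rmax(3,d)=d^2/4+O(d)$, about $3/2$ times the generic rank; the lower bound comes from monomials \cite{CCG} (see also \cite{BuT}).

For each fixed $n$, it is expected in \cite{D} that $\rmax(n,d)=c_nd^{n-1}+O(d^{n-2})$ for some constant $c_n$. Upper bounds valid for all $n$ were given in \cite{BS,J,BD}. For large $d$ they are superseded by the inequality $\rmax\le2\rgen$ of Blekherman and Teitler \cite{BlT}, slightly refined in \cite{BHMT}. This leaves the range $1/n!\le c_n\le2/n!$.

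In this paper we show that there is an absolute constant $n_0$ such that, for every $n\ge n_0$ and a suitable $C(n)$,
\begin{equation}\label{Result}
\rgen(n,d)\le\rmax(n,d)\le\rgen(n,d)+C(n)\qquad\text{for all }d>0.
\end{equation}
Hence $c_n=1/n!$, and all the nonconstant terms in the expansion of $\rmax(n,d)$ are those of the polynomial $N/n$.

We now outline the method. It suffices to write \emph{zero} as a sum of $N/n+O(1)$ powers in such a way that the addition map has surjective differential there. We project the monomials to a lattice of fixed rank $q$, with fibres of dimension $p=n-1-q$, and look for the summands over a valued field. Each summand is significant only on a few fibres, essentially those over the vertices of a lattice simplex. On a fibre, a summand acts as a simple point in an interpolation problem, and two nearly opposite summands act as a double point. We chain the summands into trees by such near cancellations. A tree of $k$ summands then accounts for $nk-p$ equations, the $p$ unused parameters being its position in the fibre. Two tasks remain. The first is to fill every fibre exactly. The second is to use the positions of the trees to solve further equations, while keeping them general enough for interpolation. For this, all but boundedly many trees receive their positions from older trees, through equations that involve many successive square roots. The choice of signs then replaces a general choice of parameters.

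Several ingredients come from earlier work. Brosch and Shapiro \cite{BrS} use a regular zero of the addition map, built with a quadratic weight on the exponents, for sums of $k$th powers of forms of degree $d$. They show that maximum and generic rank coincide in that problem when $d$ is large with respect to $n$ and $k$, a range that excludes powers of linear forms. Tropical methods for secant varieties were developed by Draisma \cite{Dr}. Lemma~\ref{Interp} is essentially \cite[Theorem~2.13]{LMR}. Our simplices are those of the Freudenthal--Kuhn triangulation, and one rounding step follows Beck and Fiala \cite{BF}.

We have not estimated $n_0$ or $C(n)$, and the values given by the proof are very large. Some restriction on $n$ is necessary, since \eqref{Result} fails for $n=2,3$. We do not treat the cases $4\le n<n_0$, and we do not decide whether $\rmax=\rgen$ for large $d$.

\section{Preparation}

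Let $\K$ be an algebraically closed field of characteristic zero. The exponents of the monomials of degree $d$ lie in an affine lattice of rank $n-1$. Any choice of affine coordinates identifies them with a set $\mathcal A\subset\Z^{n-1}$. After dividing the coefficients by multinomial coefficients, we regard forms as vectors in $\K^{\mathcal A}$. Then $(cz^\alpha)_{\alpha\in\mathcal A}$ is a $d$th power for all $c\in\K$ and $z\in(\K^*)^{n-1}$.

\begin{lemma}\label{Zero}
Let $\Phi_r$ send $(c_i,z_i)_{1\le i\le r}$ to $\left(\sum_ic_iz_i^\alpha\right)_{\alpha\in\mathcal A}$. If, over some extension of $\K$, the map $\Phi_r$ has a zero at which its differential is surjective, then $\rmax(n,d)\le r$.
\end{lemma}
\begin{proof}
By the Nullstellensatz such a zero exists over $\K$. The map is smooth there, so its image contains a Zariski neighbourhood of $0$. The image is stable under scalar multiplication, hence it is the whole space.
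\end{proof}

\begin{lemma}\label{Interp}
Let $\mathcal F\subset\Z_{\ge0}^p$ be finite, and put $\ev(x)=(x^\mu)_{\mu\in\mathcal F}$. Let $(p+1)k+l=|\mathcal F|$, and suppose that $k=0$ or that no affine hyperplane contains more than $l$ points of $\mathcal F$. Then the values of $\ev$ at $k+l$ general points, together with its first derivatives at $k$ of them, form a basis of $\K^{\mathcal F}$.
\end{lemma}
\begin{proof}
Suppose $k>0$. A space of dimension greater than $l$ of polynomials supported on $\mathcal F$ contains $P_0,\ldots,P_p$ with affinely independent leading exponents. The determinant with rows $(P_i,x_1\partial_1P_i,\ldots,x_p\partial_pP_i)$ has a nonzero leading term, so a general double point imposes $p+1$ conditions on that space. Apply this $k$ times. Finally, a general simple point imposes one condition on any nonzero space.
\end{proof}

Fix once and for all a large integer $q\equiv1\pmod4$. Let $\La=\Z^{q+1}/\Z(1,\ldots,1)$, with standard generators $e_0,\ldots,e_q$, and put
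\[
\psi(z)=\tfrac12\sum_{i<j}(z_i-z_j)^2 .
\]
The \emph{parity} of $z\in\La$ is that of $\sum z_i$. By a \emph{simplex} we mean a cyclic sequence $v_0,\ldots,v_q$ in $\La$ whose $q+1$ successive differences are $e_0,\ldots,e_q$ in some order, or their opposites. Its vertices form an affine basis of $\La$. Its \emph{flips} are the points $v_k^*=v_{k-1}+v_{k+1}-v_k$.

\begin{lemma}\label{Height}
Let $g:\La\to\mathbb Q$ be such that $g+\psi$ is affine, and suppose that $g_k=g(v_k)\in[0,3/4]$ at the vertices of a simplex. Then
\[
g(v_k^*)=g_{k-1}+g_{k+1}-g_k-1,
\]
and $g\le-1/2$ at every point that is neither a vertex nor a flip.
\end{lemma}
\begin{proof}
Let $\lambda_k\in\Z$ be the barycentric coordinates of $z$. Each function $z_i-z_j$ takes two consecutive values on the vertices, and so splits them into two cyclic arcs. Every splitting $\{I,I^c\}$ arises once. Therefore
\[
g(z)=\sum_k\lambda_kg_k-\delta,\qquad\delta=\sum_{\{I,I^c\}}\frac{\lambda_I(\lambda_I-1)}2,\qquad\lambda_I=\sum_{k\in I}\lambda_k .
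\]
Let $s$ be the sum of the negative parts of the $\lambda_k$; if $z$ is not a vertex, then $s\ge1$. The arcs of length one give $\delta\ge s$. Equality requires $|\lambda_k|\le1$ for all $k$, and $\lambda_I\in\{0,1\}$ for all arcs with $2\le|I|\le q-1$. In that case $\lambda_k=-1$ forces $\lambda_{k\pm1}=1$. Comparing the arcs that start at $k$ and at $k+1$ shows that the other coordinates vanish. So $z=v_k^*$, for which indeed $\delta=1$. In the remaining cases $\delta\ge s+1$, and $g(z)\le\frac34(s+1)-(s+1)\le-\frac12$.
\end{proof}

\begin{defn}
A \emph{cell} consists of a simplex, a \emph{height} function $g$ as in Lemma~\ref{Height}, and $q+1$ distinguished points, called \emph{inputs}, of the \emph{support} $\{g\ge0\}$. We allow the following types; vertices not mentioned have height zero.
\begin{itemize}
\item \emph{End}: one vertex has positive height. \emph{Joint}: two vertices do, and their heights have sum at most $3/4$ if they are two apart in the cyclic order. In both cases the inputs are the vertices.
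\item \emph{Link}: $(g_0,g_2)=(y,1-y)$. \emph{Fork}: $(g_0,g_2,g_4)=(y,1-y,y)$. Here $1/4\le y\le3/4$. The inputs are the points of height zero and any one vertex of positive height.
\item \emph{Head}: $g_0,g_2\in[1/4,3/4]$ and $g_1=g_0+g_2-1\in[0,1/4]$. The inputs are all points of the support except $v_1$, which is called the \emph{output}.
\item \emph{Halver}: $g_1=y\in[0,1/2]$, and $g_2,g_4,\ldots,g_{q+1}=g_0$ are alternately $(1+y)/2$ and $(1-y)/2$. The inputs are the $v_k$ and $v_k^*$ with $k$ odd. A halver with $y=0$ is a \emph{source}.
\end{itemize}
\end{defn}

By Lemma~\ref{Height}, the support consists of the vertices and of the following flips: $v_1^*$ for a link or a head, $v_1^*$ and $v_3^*$ for a fork, all odd flips for a halver. \emph{Outside the support, $g\le-1/4$.}

Call a function on $\La$ \emph{multiplicative} if it is a nonzero constant times a character. The restrictions of such functions to the support of a cell are exactly the nowhere zero solutions of
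\begin{equation}\label{Rel}
w(v_{k-1})w(v_{k+1})=w(v_k)w(v_k^*)\qquad(v_k^*\text{ in the support}).
\end{equation}
These relations express the remaining values as monomials in the values at the inputs, except for a halver. There, since $(q+1)/2$ is odd, one square root has to be extracted. The square of the value at an even vertex is $w(v_1)^{\pm1}$ times a monomial in the values at the other inputs.

\begin{defn}
A \emph{tie} between two cells is a point that has the same height, at least $1/4$, in both, and is an input of exactly one of them. A \emph{tree} is a set of cells whose supports are disjoint except for ties, each common to just two cells, and whose graph of ties is a tree. An input of height zero is a \emph{slot}. An input of positive height that is not a tie is \emph{loose}. We also regard as a tree a \emph{single} at $a\in\La$: it has height $-\psi(z-a)$ and support $\{a\}$, and $a$ is declared to be either a slot or an output.
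\end{defn}

Prescribe nonzero values at the slots of a tree, and require the two values at each tie to be opposite. Then \eqref{Rel} computes the value at the output of each head, cell after cell, up to the choice of square roots. We say that the output \emph{depends} on the slots that occur in this computation. Nothing passes through a joint.

A \emph{track} is the infinite chain of links obtained by translating the simplex of a link by all multiples of its \emph{step} $v_2-v_0=\pm(e_i+e_j)$. Its ties have heights $y$ and $1-y$ alternately, and its inputs may be directed either way. Barycentric coordinates show that a track is a tree. They also show that any link of it can be turned into a fork, and that the reflection of the simplex in $v_4$ can then be attached as an end. We call this modification a \emph{socket}. A track is cut by turning a link into an end.

A \emph{wire} is a tree of links, forks and ends. A \emph{piece} is a possibly infinite tree that stays within bounded distance of a \emph{star}, that is, of finitely many half-lines issuing from one point. A \emph{lead} is a half-track that forms the whole of the piece far out along one of these half-lines. The next lemma allows us to design trees by drawing arcs.

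\begin{lemma}\label{Wire}
For $q$ large the following hold.
\begin{enumerate}
\item[(a)] Take a joint, a fork, a halver, or a track with one fork. Choose at most three of its untied vertices of positive height, including those that are inputs. One obtains a piece by attaching suitable leads at these vertices and ends at the others.
\item[(b)] Draw the stars of finitely many pieces in $\La\otimes\R$. Pair some outward leads with inward leads, truncate them, and join each pair by a polygonal arc, so that the figure has no self-intersections. Dilate the figure by a large factor $R$. Translate the pieces to any lattice positions within a given distance of their stars, so that paired leads have ties of equal parity. Then the arcs can be replaced by wires within distance $o(R)$ of them, with no overlaps other than ties. For each wire we may choose whether, on receiving the height $y$, it delivers $y$ or $1-y$. The same holds, with $R$ even, for $\La$-periodic figures, which may contain whole tracks.
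\end{enumerate}
\end{lemma}
\begin{proof}
(a) For the ends use the reflections of the simplex in the relevant vertices. Every new point has a barycentric coordinate $2$ at the vertex in question, so there are no overlaps.

Attach the leads one at a time. Let $X$ be the union of the supports so far, and let the vertex be $0$. For a random ordering $\pi$ of the indices, take the half-track with points
\[
j(e_{\pi_1}+e_{\pi_2})+e_{\pi_1}+\cdots+e_{\pi_k},\qquad j(e_{\pi_1}+e_{\pi_2})+e_{\pi_2}\qquad(j\ge0,\ 0\le k\le q).
\]
With probability $1-O(1/q)$, the indices $\pi_1,\pi_3$ occur in no step of an earlier track. Then $|z_{\pi_1}-z_{\pi_3}|\le2$ on $X$, so only the points with $j\le2$ matter. Each of them is uniformly distributed on an orbit of the symmetric group. The points $e_{\pi_1},e_{\pi_2},-e_{\pi_{q+1}}$ have orbits of size $q+1$, which contain $O(1)$ points of $X$. Boundedly many of the other nonzero points have orbits of size about $q^2$, and the remaining $O(q)$ have orbits of size at least $\binom{q+1}3$. Each of these orbits contains $O(q)$ points of $X$. Indeed, it meets $O(q)$ cells, and a cell has at most two points with a given coordinate sum modulo $q+1$. So an overlap has probability $O(1/q)$.

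(b) We first build a corner between two tracks, each with one fork. Join the vertex $v_4$ of the first fork, by ten links of a random track, to the vertex $v_4$ of a translate of the second. By the above estimate, applied from both ends, these links avoid both tracks with positive probability. The function $z_{\pi_1}-z_{\pi_3}$ separates the two tracks from each other.

Now approximate each arc by a polygon whose sides are parallel to steps, with every step occurring. Replace the sides by portions of tracks, and insert corners. The steps generate the even sublattice, so bounded changes in the lengths of the sides make the ends match exactly. The $(q+1)/2$ steps $e_0+e_1,\ldots,e_{q-1}+e_q$ have sum zero and are odd in number. Hence we can also change the parity of the number of links without moving the ends. Parts of the figure that are not adjacent are at distance of order $R$, so they do not overlap. In the periodic case do this modulo $R\La$.
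\end{proof}

Fix a track $\mathcal T$, with step $\tau$. For a linear functional $\nu\ne0$ on $\La\otimes\R$ put $\nu_i=\nu(e_i)$ and $|\nu|=\frac12\sum|\nu_i|$. We say that $\nu$ is \emph{sorted} if $\nu_0\le\cdots\le\nu_q$. Every $\nu$ becomes sorted after relabelling the indices, and $\tau$ remains a step. When the next lemma is used with such a labelling, we say that the teeth are \emph{oriented by} $\nu$.

\begin{lemma}\label{Teeth}
Let $\ell\ge1$. There are $c>0$ and three finite trees $\tA,\tB,\tC$, called \emph{teeth}, each attached by a fork to a translate of $\mathcal T$ with heights $1/2$, with the following properties. All their points of positive height are ties. The origin is a slot of $\tA$, a tie of $\tB$, and an output of height zero of $\tC$. The slot $0$ of $\tA$ can be moved to $e_0-e_q$, with no other change, giving a tooth $\tA'$. If $\nu$ is sorted and $|\nu(\tau)|\le c|\nu|$, then at the nonzero points of the supports:
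\begin{enumerate}
\item[(i)] for $\tA$ and $\tA'$, $\nu\le-c|\nu|$, and $\nu\le-\frac78|\nu|$ at the ties;
\item[(ii)] for $\tB$, $\nu\le\frac18|\nu|$, and $\nu\le-c|\nu|$ at the ties;
\item[(iii)] for $\tC$, $\nu\le-c|\nu|$;
\item[(iv)] on the attaching fork, $\nu\le-\ell|\nu|$.
\end{enumerate}
Moreover, for \emph{every} sorted $\nu$, the slots on which the output of $\tC$ depends satisfy $\nu\le-c|\nu|$.
\end{lemma}
\begin{proof}
Put $E_k=e_0+\cdots+e_k$, and let $\sigma$ be the simplex $0,E_0,\ldots,E_{q-1}$. Let $\Gamma$ be the open convex cone on which all sorted functionals are negative. It contains $E_0,\ldots,E_{q-1}$, $e_0-e_q$ and $e_0+e_2$. For sorted $\nu$ we have $\min_k\nu(E_k)=-|\nu|$, $\nu_1\le|\nu|/q$ and $\nu_{q-1}\ge-|\nu|/q$. Let $T$ be the half-track that starts with $\sigma$ and has step $E_1$; its first flip is $e_1$.

For $\tA$, take the end with simplex $\sigma$ and tie $E_k$, where $1\le k\le q-2$, and attach the lead $E_k+T$. Every point of this lead has a positive barycentric coordinate at $E_k$. So the lead meets $\sigma$ only at $E_k$, and it misses the flip $e_0-e_q$ of the vertex $0$. Exchanging $0$ for that flip gives another simplex, which we use for $\tA'$. Choose $k$ with $\nu(E_k)$ least; then $\nu(E_k)\le-(1-1/q)|\nu|$. We regard $k$ as part of the orientation.

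For $\tB$, use the lead $T$ and put $k=(q-1)/2$. Attach at $0$ the end whose order is obtained from $0,\ldots,q$ by moving $k+1$ to the front and $k$ to the back. Its nonzero vertices have $z_{k+1}>z_k$, which never happens on $T$. At these vertices $\nu\le|\nu_k|+|\nu_{k+1}|\le4|\nu|/(q+1)$.

For $\tC$, make $\sigma$ a head with output $0$ and heights $1/2$ at $e_0$ and $-e_q$. At $e_0$ attach the lead with order $0,2,1,3,4,\ldots,q-2,q,q-1$. Its points are the translates, by nonnegative multiples of $e_0+e_2$, of
\[
e_0,\quad2e_0,\quad e_0+e_2,\quad e_0+E_k\ (2\le k\le q-2),\quad e_0-e_{q-1}.
\]
At $-e_q$ attach the image of this lead under $e_i\mapsto-e_{q-i}$, a symmetry of the head and of $\Gamma$. On the first lead $z_0>z_1$ and $z_{q-1}\le z_q$. No point of the second lead satisfies this, and in the head only $e_0$ does. All nonzero points lie in $\Gamma$, except $e_0-e_{q-1}$ and $e_1-e_q$, and the output does not depend on these two. A sorted $\nu$ is nonpositive at them, and vanishes at one of them only if it is proportional to $(-1,\ldots,-1,q)$ or $(-q,1,\ldots,1)$. Neither of these vanishes at a step.

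All the leads point into $\Gamma$. By Lemma~\ref{Wire} we complete the teeth inside $\Gamma$, as far from its boundary as we wish. For $\tA$ and $\tB$ we wire the lead to a fork on a translate of $\mathcal T$. For $\tC$ we wire each lead to a source. We then feed a joint from one of these sources and from a fork on a translate of $\mathcal T$. The constant $c$ exists by compactness.
\end{proof}

We end this section by choosing a projection of the monomials. Given $\varphi>0$, approximate a ball by a rational simplicial polytope and rescale. We get a simplicial lattice polytope $Q\subset\R^{q-1}$ and a large $\rho$ such that all subgradients of the gauge $\|\cdot\|$ of $Q$ at any $x\ne0$ are within $\varphi/\rho$ of $x/(\rho|x|)$. Let $f_1,\ldots,f_q$ be the standard basis of $\Z^q$. Give the indeterminates weights $\omega_i\in\Z^q$: one for each vertex of $Q$, one for each of $f_1,\ldots,f_{q-1},\pm f_q$, and weight $0$ for all the others, of which there are many. The \emph{site} of an exponent $\alpha$ is $a=\sum\alpha_i\omega_i$. With $p=n-1-q$, choose affine coordinates in which $\alpha=(a,\mu)\in\Z^q\times\Z_{\ge0}^p$. Let $\mathcal F_a$ be the set of those $\mu$ that occur with $a$, and $D(a)=|\mathcal F_a|$. The \emph{depth} of $a=(x,y)\in\R^{q-1}\times\R$ is
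\[
h(a)=d-\|x\|-|y|.
\]
The sites lie in the bipyramid $h\ge0$.

\begin{lemma}\label{Count}
There are $\Lambda$, depending only on $Q$, and $\gamma,h_*>0$, depending only on $Q$ and $n$, such that
\[
D(a)\le\Lambda\gamma\max\{h(a),h_*\}^p,\qquad D(a)\ge\gamma h(a)^p\ \text{ if }h(a)\ge h_*.
\]
As $h(a)\to\infty$, uniformly in $a$ and $d$, a hyperplane contains $O(h(a)^{p-1})$ points of $\mathcal F_a$, and $D(a+v)/D(a)\to1$ for each fixed $v$.
\end{lemma}
\begin{proof}
Let $F(a,d)$ be the polytope of nonnegative real exponents of degree $d$ and site $a$, and put $h=h(a)$. The bipyramid is simplicial, so $F(a,d-h)$ is one point $\alpha^0$. The polytope $F(a,d-h+s)$ contains $\alpha^0+sF(0,1)$. It has diameter $O(s)$, because the exponents whose weights lie off the relevant facet are $O(s)$, and they determine the others.

The same is true if only the indeterminates of nonzero weight are used. The volume $V(s)$ of that smaller polytope therefore lies between two positive multiples of $s^e$, where $e$ is its dimension and the two constants depend only on $Q$. The volume of $F(a,d)$ is a fixed multiple of $\int_0^h(h-s)^{p-e-1}V(s)\,ds$, and differs from $D(a)$ by $O(h^{p-1})$. This gives all but the last assertion.

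For that one, $F(a+v,d+k)$ contains a translate of $F(a,d)$ for some $k$ depending only on $v$. A homothety with centre $\alpha^0$ shows that raising the degree by $k$ multiplies the volume by at most $(1+k/h)^p$. Use these two facts for $v$ and $-v$.
\end{proof}

\section{The upper bound}

We shall identify $\La$ with the lattice $\Z^q$ of sites. The \emph{load} of a family of trees at $a$ is the number of slots at $a$, plus $p+1$ times the number of ties and loose inputs at $a$. Constants in $O(\cdot)$ may depend on $n$, but not on $d$.

\begin{prop}\label{Layout}
There is $n_0$ with the following property. For $n\ge n_0$ and $d$ large, there are an identification $\La=\Z^q$ independent of $d$, a finite family of finite trees supported on the sites with $D>0$, and a total order of these sites, as follows. The first $O(1)$ sites are called \emph{exceptional}, and $m=O(\log d)$ of the others, $b_1<\cdots<b_m$, are called \emph{birth sites}. Every point of positive height is a tie, an output or a loose input. Outputs and loose inputs occur only as listed below.
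\begin{enumerate}
\item At an exceptional site, $D(a)$ and the load are $O(1)$. At any other site the load is $D(a)$; if a tie or a loose input is present there, the number of slots is at least the size of every hyperplane section of $\mathcal F_a$.
\item A site that is neither exceptional nor a birth site carries exactly one output, of height zero. It is a single, or it depends through $O(1)$ cells on slots at earlier sites. Chains of sites under this dependence have length $O(d)$.
\item Put $\kappa_j=2(m-j+1)\lceil d^{3/2}\rceil$ and $\eta_j=2^{-\kappa_j-3}$. For some $k_j$, the site $b_j$ carries $k_j$ loose inputs of joints and $k_j$ outputs, all of height $\eta_j$, and $pk_j$ outputs of height $\eta_j/4$. Each of these outputs depends on slots at earlier sites through $O(d^2)$ cells, which include at least $\kappa_j$ halvers in succession.
\item Only $O(1)$ trees have no loose input. Every other tree has exactly one, and it precedes the rest of the support of that tree.
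\end{enumerate}
\end{prop}
\begin{proof}
The constants are chosen in the order
\[
q,\ R,\ \ell,\ K,\ 1/\varphi,\ \beta,\ p,\ L,\ M,\ S,\ 1/\theta,\ J,\ H,\ d,
\]
each large in terms of the preceding ones, with $R$ dividing $K$ and $L$. The letter $C$ denotes constants that depend only on $q,R,\ell,K$, and $O_p$ indicates dependence on the constants up to $p$.

\medskip\noindent\emph{Step 1: the geometry of the sites.}
Complete $\tau$ to a basis $u_1,\ldots,u_{q-1},\tau$ of $\La$, and identify $\La$ with $\Z^q$ by
\[
\tau=f_1,\qquad u_i=Mf_i+f_{i+1}.
\]
Thus a move by $\tau$ changes the depth by at most $1$, while other moves typically change it by about $U=M/\rho$. We write $|v|_\La$ for a norm on $\La$ that does not depend on $M$.

Let $\hs$ be the convolution of $h$ with a smooth radial bump function of radius $S$ on $\R^q$. It differs from $h$ by at most $2S$, and its second derivatives are $O(1/S)$. Put $\nu_a=-d\hs(a)$. Call $a=(x,y)$ \emph{axial} if $|x|\le S/\varphi$, and \emph{central} if in addition $|y|\le S$. At non-central points the gradient of $\hs$ has length at least $1/(2\rho)$.

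At a non-axial point, the choice of $Q$ shows that $\nu_a/U$ is within $C\varphi$ of the functional with values $x_i/|x|$ at $u_i$ and $0$ at $\tau$. Hence $|\nu_a|/U$ lies between two positive constants depending only on $q$, and $|\nu_a(\tau)|\le C\varphi|\nu_a|$. Moreover,
\begin{equation}\label{Lin}
|h(a+v)-h(a)+\nu_a(v)|\le C\varphi|\nu_a|\qquad\text{for }|v|_\La\le K.
\end{equation}
We take $C\varphi$ much smaller than the constant $c$ of Lemma~\ref{Teeth}.

The exceptional sites are those with $d-|y|\le8H$, near the two tips of the bipyramid. They come first. Next come the other sites with $\hs\le H$, which are not axial, ordered by
\[
o=\sqrt{(\hs-H/2)^2+S^2}+y .
\]
The remaining sites follow, ordered by $\hs$. Put $\nu_a'=do(a)$ in the second group and $\nu_a'=d\hs(a)$ in the third. The gradient of $o$ has length at least $1/(4\rho)$: its last component is at least $1/2$ unless the coefficient of $d\hs$ has absolute value at least $1/2$. Up to a relative error $C\varphi$, we have $\nu_a'=\nu_a$ where $\hs\le H/4$, and $\nu_a'=-\nu_a$ where $\hs\ge3H/4$.

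Consider a tooth $\tC$ oriented by $\nu'_a$ and placed at a site $a$ that is neither exceptional nor central. By the last assertion of Lemma~\ref{Teeth}, and since $S$ is large, its output depends only on sites where the ordering function is smaller by a fixed positive amount. If $a$ is in the second group, those sites still have $\hs\le H$. So such teeth satisfy (2).

\medskip\noindent\emph{Step 2: the network and the twigs.}
Lemma~\ref{Wire} gives an $R\La$-periodic \emph{network} as follows. There is a \emph{node}, which is a branched wire, for each point of $R\La$. Nodes that differ by $Ru_i$ or $R\tau$ are joined by three alternative edges. The \emph{plain} edge is a wire that transmits the height unchanged from node to node. The two \emph{halving} edges, one for each direction, contain two halvers each and apply $y\mapsto(1-y)/2$ twice. (Each halver changes the parity of the ties, so two of them restore it.) Each node is also wired to forks on two tracks, translates of $\mathcal T$ and $-\mathcal T$. A subtree of the grid $R\La$ gives a tree of cells, once the unused wires are cut. We use plain edges unless otherwise stated. We take $K$ much larger than the diameters of the nodes, edges and teeth.

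A \emph{block} is a set $\{z,z+\tau,\ldots,z+(L-1)\tau\}$. A \emph{twig} is a portion, with heights $1/2$, of one of the two tracks at a node, in any translate of the network. It starts at the node, runs for $K$ links, and then has its ties on a block. The position of the node is its \emph{root}. A twig of shape $\mathcal T$ can carry a tooth at every $K$th point of its block. A twig of either shape can carry sockets with the same spacing. The new tie of a socket is displaced from the block by a fixed vector $u$ for one shape, and by $-u$ for the other.

Consider each block that contains a site with $D>0$ and $d-|y|>7H$. Let $z$ be its first point, and $D_z$ the maximum of $D$ on it. Put $\zeta=h(z)/|\nu_z|$, or $\zeta=\infty$ if $z$ is axial. We install twigs that \emph{offer} teeth or sockets; which offers are accepted will be decided in Step~6. Offers are made only at non-exceptional sites with $D>0$, and teeth are oriented by $\nu_z$.
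\begin{enumerate}
\item[(I)] If $\zeta\le p/(2\log p)$, install $K\lceil D_z/L\rceil$ twigs, placed so as to offer $\lceil D_z/L\rceil$ teeth $\tA$ at each site of the block.
\item[(II)] If $p/(2\log p)<\zeta\le2p/\beta$, offer in the same way $\lceil D_z/(pL)\rceil$ teeth $\tB$ at each site.
\item[(III)] If $\zeta>p/\beta$, install on the block $\left\lfloor\frac{(1-2\varepsilon)D_z}{2(p+1)L}\right\rfloor$ twigs of each shape. Each offers a socket at every $K$th point, the residues modulo $K$ being evenly distributed.
\end{enumerate}
Here $\varepsilon=e^{-C\varphi\beta}/(18K\Lambda)$, with $C$ as in Step~5. Note that (II) and (III) overlap.

Call a non-exceptional site \emph{thick} if $h\ge\sqrt M$. We also install \emph{permanent} teeth, each on a twig of its own. Every thick site $a$ gets $2\lceil h(a)^{p-1/2}\rceil$ teeth $\tA$ and $\lceil h(a)^{p-1/2}\rceil$ teeth $\tA'$, oriented by $\nu_a$ (arbitrarily if $a$ is central). Every non-exceptional, non-central site with $D>0$ gets the tooth $\tC$ of Step~1; at the birth sites, chosen below, this tooth is omitted. Every central site gets a single as its output.

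By Lemma~\ref{Teeth}(iv), the depth of every root $z$ is at least a fixed multiple of $\ell U$, the multiple depending only on $q$. This is much more than the variation of $h$ along an edge. By Lemma~\ref{Count}, the number of twigs with root $z$ is $O_p(h(z)^p/L)$.

\medskip\noindent\emph{Step 3: collecting the twigs into trees.}
Number the twigs at each root $1,2,\ldots$ . Let $\Pi$ be the lattice spanned by the $10Ku_i$ and $2L\tau$. Put two twigs in the same tree if they have the same number and their roots are congruent modulo $\Pi$. The twigs of one tree belong to one translate of the network, and they are disjoint together with all their teeth and sockets. Their roots lie in \emph{layers}, hyperplanes parallel to $u_1,\ldots,u_{q-1}$ and $2L\tau$ apart. The teeth and sockets stay away from the layers.

From each root draw a \emph{road} in its layer, along edges that increase the depth, until it becomes axial. This is possible by \eqref{Lin}. Along an edge of the road $\|x\|$ decreases by a multiple of $RU$, while $y$ changes by at most $R$. So the road becomes axial at depth at least $4H$.

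Choose $J$ vertical lines through points of $R\La$, called \emph{lanes}. Their $x$-coordinates lie in the cone over one facet of $Q$, far from its walls and from each other. Thus $\hs=h$ is affine around the lanes, away from $y=0$. Put $H_g=2^{g+3}H$. A tree has \emph{stage} $g\ge1$ if the least depth of its roots lies in $[2H_g,4H_g)$, and stage $0$ if that depth is less than $2H_1$. Only stages with $H_g\le d/2$ occur. There are $O(H_g^p)$ trees of stage $g$, with a constant independent of $\theta,J,H$. Distribute them evenly among the lanes.

Give each tree a \emph{trunk}. This is a path in its grid that follows its lane at bounded distance over the range $h\ge3H_g/2$, or $h\ge H$ at stage $0$. It uses edges parallel to the $u_i$ only in the layers, and edges parallel to $\tau$ only midway between the columns of twigs. Extend the roads within their layers to the trunk. Keep a subtree of the resulting graph that contains the trunk and all the roots. At stage $0$, wire a source to the trunk.

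\medskip\noindent\emph{Step 4: the birth sites.}
For each $g\ge1$ with $H_g\le d/2$, we add $(p+1)\lceil\theta H_g^p\rceil$ further trees, the \emph{helpers} for stage $g$. We count them among the trees of stage $g-1$, and distribute them evenly among the lanes. Since $J$ is large, each lane has at most $\theta H_g^p$ trees of stage $g$. For each $g\ge1$ and each lane that has trees of stage $g$, choose on the lower half of the lane a point of $R\La$ with $H_g\le h<H_g+R$. These are the birth sites.

Let a tree have its stage and lane corresponding to $b=b_j$. Place at $b$ the end and the lead with which $\tA$ begins, oriented by $\nu_b$, with $E_k$ of the parity needed. Turn the end into a joint by giving $b$ the height $\eta_j$. This is the loose input. The other points of the joint and of its lead are deeper than $b$. By Lemma~\ref{Wire}, wire a source to this lead and to an ascending path of the grid, inside the half-space $h>h(b)$. Up to translation there are finitely many cases, so this takes place within a bounded distance of $b$. Continue the path along the lane to the trunk. This gives (4) for the trees of Step~3.

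A helper for stage $g$ starts in the same way, or from a source if $g=1$. It continues by paths in the grid towards the birth sites of stage $g$. At $b_j$ we need $(p+1)k_j$ helpers, where $k_j\le\theta H_g^p$ is the number of loose inputs. Each of them gets at $b_j$ the head and the two leads with which $\tC$ begins, oriented by $-\nu_{b_j}$. Inside $h<h(b_j)$, wire each lead to a path of the grid that starts at a source. Attach one of these two wires to the rest of the helper through a fork and a joint.

The heights $y_0=1/2$, $y_{i+1}=(1-y_i)/2$ lie in $[1/4,1/2]$ and satisfy
\[
y_i=\tfrac13+\tfrac16\left(-\tfrac12\right)^i,\qquad y_\kappa-y_{\kappa+2}=2^{-\kappa-3}\quad(\kappa\text{ even}).
\]
Put $\kappa/2$ halving edges on one path and $\kappa/2+1$ on the other, and let them deliver $y_\kappa$ and $1-y_{\kappa+2}$ to the head. The output has height $\eta_j$ for $\kappa=\kappa_j$, and $\eta_j/4$ for $\kappa=\kappa_j+2$.

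A helper needs at most $2J$ such paths, each with $O(d^{3/2}\log d)$ edges. We lay them out disjointly in the region $\frac35H_g<\hs<\hs(b_j)$. There is room for them, since along a facet of the bipyramid this region contains a slab of thickness $H_g/4$ and of width proportional to $d$ in the other $q-1$ directions. Now (3) and (4) hold.

\medskip\noindent\emph{Step 5: estimates for the load.}
The \emph{principal load} at $a$ is that of the slots and ties placed at $a$ by accepted offers at $a$, and of the ties on the blocks in (III). The rest is the \emph{side load}. We claim that, whichever offers are accepted, the side load vanishes where $h<\sqrt M$, and is at most $\varepsilon D(a)$ at thick sites. The vanishing follows from Lemma~\ref{Teeth}, \eqref{Lin} and the lower bound for the depth of the roots.

A site meets the teeth or sockets offered at no more than $C$ sites, and the twigs installed for no more than $CL$ blocks. We compare the values of $D$ by Lemma~\ref{Count}, and obtain the following bounds, as fractions of $D(a)$. Rounding errors are negligible because $M$ is large.
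\begin{itemize}
\item In (I), slots are deeper than the block by $c|\nu_z|/2$, and ties by $3|\nu_z|/4$. Their contribution is at most
\[
C\Lambda\left(\left(1+\tfrac{c\log p}p\right)^{-p}+p\left(1+\tfrac{3\log p}{2p}\right)^{-p}\right)\le2C\Lambda\left(p^{-c}+p^{-1/2}\right).
\]
\item In (II), slots are shallower than the block by at most $|\nu_z|/4$, and ties are deeper by $c|\nu_z|/2$. Their contribution is at most
\[
C\Lambda\left(\tfrac1p\left(1-\tfrac{\log p}{2p}\right)^{-p}+\left(1+\tfrac{c\beta}{4p}\right)^{-p}\right)\le2C\Lambda\left(p^{-1/2}+e^{-c\beta/4}\right).
\]
\item In (III), slots contribute at most $C\Lambda e^{C\beta}/p$, and the ties that precede the blocks contribute $O_p(1/L)$.
\item A road through $a$ comes from a root of depth at most $2h(a)$, and at most $C$ classes modulo $\Pi$ have a layer near $a$. So the roads contribute $O_p(1/L)$.
\item Permanent teeth and their twigs contribute $O_p(LM^{-1/4})$.
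\item Trunks, loose inputs and helpers contribute $O_p(\theta)$, by summing a geometric series over the stages.
\end{itemize}
Since $C\varphi<c/8$, a large $\beta$ makes the term in $e^{-c\beta/4}$ smaller than $\varepsilon/2$. The later choices make the sum of the other terms smaller than $\varepsilon/2$. This proves the claim. The same bounds show that the exceptional sites have bounded load.

If no offer at a thick site $a$ is accepted, its load is at most $(1-\varepsilon/2)D(a)$, because $D$ is nearly constant on blocks. If all are accepted, its load is at least $D(a)$. This is clear when the $L$ blocks through $a$ all fall under (I) or (II). Otherwise all blocks through $a$ and $a\pm u$ fall under (III). If $a$ is not axial, then by \eqref{Lin} one of $a\pm u$ has depth at least $h(a)-C\varphi|\nu_a|$. There $D$ is at least $e^{-C\varphi\beta}D(a)/(2\Lambda)$. This lower bound also holds for axial $a$, where $h(a)>H$. So the sockets at $a$ have load at least $3\varepsilon D(a)$, which is enough.

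\medskip\noindent\emph{Step 6: making the loads exact.}
At a non-exceptional site that is not thick, all blocks fall under (I), and we accept exactly $D(a)$ offers.

At thick sites we first accept a real fraction $s(a)\in[0,1]$ of every offer. The loads are affine functions of these fractions, and the estimates of Step~5 remain valid by convexity. Our target is $D(a)$, or $D(a)-C_1$ at central sites, for a constant $C_1$ specified below. Given the other fractions, exactly one value of $s(a)$ meets the target at $a$, and it varies continuously. By Brouwer's theorem all targets can be met at once.

For a thick non-central site $a$, let $a^+$ be the site to which its teeth $\tA'$ move the slot. It is thick or exceptional, and $\hs(a^+)-\hs(a)$ is bounded below by a positive constant independent of $H$. Iteration therefore leads to a central or an exceptional site. The \emph{basin} of a central site consists of the sites that lead to it.

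At each site there are at most $C$ kinds of offers, and we now have a real number of each kind. Let these numbers vary between the adjacent integers, keeping the total load of each basin fixed. At a vertex of the resulting polytope, the number of non-integers is at most the number of basins. Round these arbitrarily. The error is now at most $Cp$ at each site. The total error on a basin is bounded independently of $d$ and $C_1$, and we take $C_1$ larger than this bound.

Finally, go through the thick non-central sites in the order of increasing $\hs$. Pass the accumulated error from $a$ to $a^+$, by exchanging permanent teeth $\tA$ and $\tA'$. If $h(a)\le H$, the sites that lead to $a$ are not axial, and each move increases $h$ by at least $1$; so there are at most $Ch(a)^q$ of them. If $h(a)>H$, there are $O(h(a)^q)$, with a constant independent of $H$. In both cases the accumulated error is less than $h(a)^{p-1/2}$, so there are enough teeth. At least $h(a)^{p-1/2}$ slots remain at $a$, which exceeds the size of every hyperplane section by Lemma~\ref{Count}. Each central site is left with a bounded nonnegative deficit, which we fill with singles. This proves (1).
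\end{proof}

\begin{prop}\label{Main}
For $n\ge n_0$ and $d$ large, there is $r\le N/n+O(1)$ such that $\Phi_r$ has a zero with surjective differential over an extension of $\K$.
\end{prop}
\begin{proof}
Take the trees of Proposition~\ref{Layout}, and add $D(a)$ singles as slots at each exceptional site $a$. Let $r$ be the total number of cells and singles. A tree with $k$ cells has $(q+1)k$ inputs, of which $k-1$ are ties. Its total load is thus $nk-p$ if it has no loose input, and $nk$ if it has one. By (1) and (4), $nr=N+O(1)$.

We work over the field $\K((t^{\mathbb Q}))$ of Hahn series, which is algebraically closed and complete for its valuation $\val$. To a cell of height $g$ we assign the vector
\[
\left(t^{-g(a)-\psi(a)}w(a)x^\mu\right)_{(a,\mu)\in\mathcal A},
\]
where the multiplicative function $w$ and the \emph{position} $x$, a point of the $p$-dimensional torus, are unknown. We do the same for a single, with $w$ a constant that may vanish. Since $g+\psi$ is affine, these are admissible summands for $\Phi_r$. Their sum vanishes if and only if, at every site $a$,
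\begin{equation}\label{Site}
\sum t^{-g(a)}w(a)\ev(x)=0,
\end{equation}
where $\ev$ refers to $\mathcal F_a$ and the sum is over all cells and singles.

At $b_j$, match the loose inputs with the outputs of height $\eta_j$, and call each pair a \emph{birth}. For a tie or a birth of height $g$ at $a$, let $w',x'$ belong to the cell of which $a$ is an input, and $w,x$ to the other. Introduce a scalar $\xi_0$ and a vector $\xi$ by
\begin{equation}\label{Tie}
w'(a)=-w(a)+t^g\xi_0,\qquad x'=x-t^g\xi/w(a).
\end{equation}
The two corresponding terms of \eqref{Site} add up to
\begin{equation}\label{Pair}
\xi_0\ev(x)+\partial_\xi\ev(x)+\sum_{i\ge1}\left(t^g/w(a)\right)^iG_i,
\end{equation}
where $G_i$ is a polynomial over $\K$, homogeneous of degree $i+1$ in $(\xi_0,\xi)$.

The \emph{full system} consists of \eqref{Rel}, \eqref{Tie} and \eqref{Site}, rewritten with \eqref{Pair}. Its unknowns are the values of the $w$ on the supports, the positions, and the pairs $(\xi_0,\xi)$. We fix some of them. One cell or single in each tree without loose input gets a general position in $(\K^*)^p$. Singles that are outputs get $w=1$. At exceptional sites, all slots but the added singles get the value $1$, and all ties get $(\xi_0,\xi)=0$. The system is now square: the unknowns belonging to a site, namely the values at its slots and its pairs $(\xi_0,\xi)$, number exactly $D(a)$.

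The \emph{reduced system} is obtained by two deletions. In \eqref{Site} we delete the terms for which $a$ is outside the support. For ties, but not for births, we delete the terms containing $t^g$ in \eqref{Tie} and \eqref{Pair}. All deleted terms have coefficients of valuation at least $1/4$. In the reduced system, all cells of a tree have the same position.

Regard the positions of the trees as indeterminates. Let $P$ be the product of the following determinants, taken in all possible ways.
\begin{enumerate}
\item[(i)] For each site, the determinant of the vectors $\ev(x)$, $\partial_i\ev(x)$ that multiply its unknowns.
\item[(ii)] The same, with the vector of one slot replaced by that of one output at the site, of height $0$ or $\eta_j/4$.
\item[(iii)] For $b_j$, the same as in (i), with the $pk_j$ derivatives coming from births replaced by the vectors of the outputs of height $\eta_j/4$.
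\end{enumerate}
The slots, ties and outputs at a site belong to different trees. Hence $P\ne0$, by (1) and Lemma~\ref{Interp}. Its degree $\Delta$ is $d^{O(1)}$.

We solve the reduced system site by site. The position of a tree with a loose input will be determined at that input. By (4), it is then known before the tree occurs anywhere else. All positions will have coordinates of valuation zero. Substitute the known positions in $P$, and call the least valuation of a coefficient the \emph{content}. By Gauss's lemma, the content bounds the valuation of each of our determinants whose positions are all known.

Put $\eta_0=0$. We maintain the following bound, with $C$ now depending on $n$. From $b_j$ until just before $b_{j+1}$, the content and the numbers $|\val w(a)|$, for the slots of cells at the sites already treated, are at most
\[
B_j=C^d\eta_j .
\]
Since $\eta_{j+1}\ge4^{d^{3/2}}\eta_j$, we have $d^{O(1)}B_j=o(\eta_{j+1})$.

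At an exceptional site we solve a linear system over $\K$ for the added singles. At a site as in (2), the value at the output is already known. By Cramer's rule, the value at each slot is that value times a quotient of determinants (ii) and (i), up to sign. Each link of a dependence chain thus multiplies the bound on the valuations by a constant and adds the content. The chains have length $O(d)$. So it is enough to show that at $b_j$ the content, and the absolute valuations at the slots, can be kept below $d^{O(1)}\eta_j$.

Write $\eta=\eta_j$. By (3), the values at the outputs at $b_j$ are known, and have valuations $o(\eta)$. By changing square roots in the successive halvers, we can multiply each of them by an arbitrary $2^{\kappa_j}$th root of unity. This changes no slot value, and no equation at an earlier site. Let $\chi$ be the vector of these roots of unity for the $pk_j$ outputs of height $\eta/4$.

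The linear part of the equation at $b_j$ has the determinant (i), of valuation $o(\eta)$. Its constant term is $t^{-\eta/4}$ times a linear function of $\chi$. Its nonlinear terms are those of \eqref{Pair}. By Hensel's lemma it has a solution
\[
t^{-\eta/4}\left(A\chi+\text{terms of valuation at least }\eta/2\right),
\]
at which the Jacobian determinant has the same valuation as (i). The entries of the matrix $A$ have valuations at least $-o(\eta)$. By (ii), those in the rows of the slots have valuations $o(\eta)$. By (iii), the square submatrix that gives the vectors $\xi$ of the births is invertible, and the entries of its inverse have valuations at least $-o(\eta)$. So, by \eqref{Tie}, the new positions are jointly
\[
x'=x+\Theta\chi' .
\]
Here $\chi'-\chi$ and $\Theta$ have entries of positive valuation, $\Theta$ does not depend on $\chi$, and $t^\eta\Theta^{-1}$ is integral.

Substitute $x+\Theta\chi$ for the new positions in $P$, with $\chi$ indeterminate. The content of the result is at most $B_{j-1}+\Delta\eta$. Multiply this polynomial by the components of $A\chi$ that belong to slots, normalize the product to have content zero, and reduce it modulo the maximal ideal. We get a nonzero polynomial over $\K$ of degree $d^{O(1)}<2^{\kappa_j}$. It remains nonzero for some choice of the roots of unity $\chi$. With this choice the new content is at most $B_{j-1}+\Delta\eta$, and the values at the slots have valuations $-\eta/4+o(\eta)$, as required.

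After the last site, \eqref{Rel} and \eqref{Tie} give all the remaining values. We have solved the reduced system. In the order in which it was solved, its Jacobian matrix is block triangular. The block of a site has the valuation of its determinant (i). The determinant of the block of a cell is a monomial with coefficient $\pm1$ or $\pm2$, and that of a tie or birth is $\pm1$.

Therefore the Jacobian determinant, and all the unknowns that must be invertible, have absolute valuation at most $d^{O(1)}B_m$. The other unknowns and the coefficients have valuation at least $-d^{O(1)}B_m$. The full system has size and degree $d^{O(1)}$. Since $\eta_m<4^{-d^{3/2}}$, every quantity $d^{O(1)}B_m$ tends to zero. Our point thus satisfies the full system up to errors of valuation at least $1/4-o(1)$, while its Jacobian determinant has valuation $o(1)$. By Hensel's lemma, the full system has an exact solution with nonzero Jacobian determinant.

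The equations \eqref{Rel} only say that the functions $w$ are multiplicative, and \eqref{Tie} only define $\xi_0$ and $\xi$. So this solution is a zero of $\Phi_r$ at which the differential is surjective.
\end{proof}

\begin{prop}\label{Bound}
For every $n\ge n_0$ there is a constant $C(n)$ such that every form of any degree $d>0$ in $n$ indeterminates is a sum of at most
\[
\frac1n\binom{n+d-1}d+C(n)
\]
$d$th powers of linear forms.
\end{prop}
\begin{proof}
For large $d$, combine Proposition~\ref{Main} with Lemma~\ref{Zero}. The finitely many remaining degrees are absorbed in $C(n)$.
\end{proof}

\begin{rem}
A general element of $\mathrm{GL}_n$ moves all the linear forms of a regular zero off any given proper closed cone. The proof of Lemma~\ref{Zero} then gives decompositions that avoid this cone. Hence Proposition~\ref{Bound} also holds for the open Waring rank studied in \cite{BS,J,BD}.
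\end{rem}

\begin{prop}
For every fixed $n\ge n_0$ we have $\rmax(n,d)=\rgen(n,d)+O(1)$. In particular, $\rmax(n,d)=d^{n-1}/n!+O(d^{n-2})$.
\end{prop}
\begin{proof}
This follows from Proposition~\ref{Bound} and the inequalities $N/n\le\rgen(n,d)\le\rmax(n,d)$.
\end{proof}

\end{document}
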